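\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\bibpunct[, ]{(}{)}{,}{a}{}{,}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\JLP}{J^{\rm LP}}

\title{Near-Optimal Multi-Armed Bandit Policies at Every Horizon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the multi-armed bandit problem with $k$ simultaneous pulls over $T$ periods. Each arm is an arbitrary Markov decision process that stays frozen while idle. We give a polynomial-time policy that earns a fraction $1-O(1/\sqrt k)$ of the value of Whittle's relaxation, and hence of the optimum. The constant is absolute: it does not depend on the horizon, the number of arms, their state spaces or the range of their rewards. No martingale, indexability or mixing assumption is made, and the order $1/\sqrt k$ is exactly the worst-case gap of the relaxation. Earlier guarantees at this level of generality either lose a constant factor or deteriorate with $T$. We also determine, up to absolute constants and for every $k$, the worst-case cost of limiting how often an arm may be brought back. In particular, the price of irrevocability for general bandits is $\Theta(\log T/\log\log T)$.
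\end{abstract}

\section{Introduction}

A retailer has room to display $k$ of its $n$ products and may revise the display every week. It earns from a product, and learns about it, only while that product is on the shelf. This is a multi-armed bandit problem with $k$ simultaneous pulls \citep{CG07}. The standard approach, which goes back to \citet{W88}, is to enforce the shelf constraint only in expectation and then repair the solution of the relaxed problem.

\citet{FM08} showed that a very restrained repair already has a uniform guarantee. Their policy is \emph{irrevocable}, in that a product that leaves the shelf never returns, and it earns at least $1/8$ of the optimum when the arms have decreasing returns. That assumption holds if a pull merely samples an unknown demand rate. It can fail if the retailer also experiments with prices, or if a product needs exposure before it sells. In those cases much of the reward may come at the end of a long sequence of pulls, and a single period of delay can forfeit it. Farias and Madan asked what happens for richer classes of arms, and what happens when $n$, $k$ and $T$ grow together.

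One expects the relaxation to become accurate on a large shelf. The difficulty is the horizon. However large $k$ is, over enough periods the relaxed solution may overfill the shelf again and again, and each repair disturbs everything that follows. This leads to the question we address: can the relaxation be repaired at a loss that vanishes with $k$ alone, and how often must such a repair bring an arm back?

Call a maximal run of consecutive periods in which an arm is pulled a \emph{session}. Irrevocable policies are those with at most one session per arm. Our contributions are as follows.

\begin{itemize}
\item We introduce the \emph{lending policy} and prove that on every instance it earns a fraction $1-O(1/\sqrt k)$ of the value of the relaxation (Theorem~\ref{th:main}). This order is best possible. The guarantee holds pull by pull: each pull of the relaxed solution is made, and made on time, with probability $1-O(1/\sqrt k)$. It therefore also covers deadlines and arbitrary nonincreasing discount sequences.

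\item We show that a simple priority rule earns a fraction $1-O(\epsilon)$ with $O(\epsilon^{-1}\log T)$ sessions per arm, once $k$ is at least of order $\epsilon^{-2}\log(1/\epsilon)$. Under decreasing returns, $O(\epsilon^{-1}\log(1/\epsilon))$ sessions suffice (Theorem~\ref{th:simple}).

\item We prove that with $q$ sessions per arm, the fraction of the optimum that can be guaranteed is
\[
\Theta\left(\min\left\{1,\ \frac{q}{\log T}\,\log\Big(2+\frac{\log T}{q}\Big)\right\}\right),
\]
uniformly in $k$ (Theorem~\ref{th:price}). Thus, for general arms, order $\log T$ sessions are necessary even for a constant factor, and on a large shelf they suffice for near-optimality.
\end{itemize}

\subsection{Relevant Literature}

With one pull per period and geometric discounting, an index policy is optimal for Markov chain arms \citep{GJ74}. Two kinds of guarantee are known beyond that case.

The first kind is uniform but loses a constant factor. \citet{GM13} improved the factor of Farias and Madan to $1/2-\epsilon$ for Bayesian arms. \citet{GKMR11} obtained the first constant factor without a martingale assumption, and showed that irrevocable policies can then lose an unbounded factor. \citet{Ma18} obtained the factor $4/27$ for arms that are Markov decision processes. The last two results are stated for $k=1$. Their constants carry over to every $k$ if arms are assigned to slots at random, but do not improve in the process. Ma's algorithm ranks pulls by their dates in the relaxed solution and stops interrupting an arm that has been busy for a large share of the time. The priority rule of Section~\ref{sec:simple} is a version of that idea. Our counting argument for it is the classical one for unit jobs with precedence constraints \citep{BGJ77}.

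The second kind is asymptotically exact but not uniform. \citet{WW90} proved that Whittle's policy is asymptotically optimal for long-run average rewards under a global attractor condition, and \citet{NG25} treat heterogeneous arms under a mixing condition. For finite horizons, \citet{HF17}, \citet{ZJW19}, \citet{BS20}, \citet{ZF21} and \citet{GNJT23} give policies whose additive loss is sublinear in $n$, typically of order $\sqrt n$. These results allow restless arms, which ours do not. However, their constants grow with the horizon and with the largest reward, so they give no bound on the relative loss in terms of $k$ alone. For restless arms no such bound against the relaxation exists (Section~\ref{sec:end}).

Our pull-by-pull guarantee is of the type sought in online contention resolution \citep{FSZ16}. For $k$ units that are each used once, \citet{HKS07} obtained a loss of $O(\sqrt{\log k/k})$, and \citet{A14} removed the logarithm. See \citet{ANN26} for reusable units. In those problems each request is accepted or rejected once. Here an arm makes an unbounded chain of dependent requests, and a pull is possible only after all of its predecessors.

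The paper proceeds as follows. Section~\ref{sec:model} states the model and reduces it to a scheduling problem. Section~\ref{sec:simple} analyzes the priority rule. Section~\ref{sec:main} builds the lending policy from it and proves the main theorem. Section~\ref{sec:price} determines the price of irrevocability, and Section~\ref{sec:end} concludes.

\section{Model}\label{sec:model}

There are $n$ independent arms. Arm $i$ has finite state and action sets, a known initial state $x_i^0$, rewards $r_i(x,a)\ge0$ and a transition kernel $P_i$. The idle action $\phi$ earns nothing and leaves the state unchanged. Any other action is a \emph{pull}. In each period $t=1,\dots,T$, at most $k$ arms may be pulled, once each. Let $J^*$ be the largest expected total reward of any policy. We write $\log$ for the logarithm to base $2$. All implied constants are absolute, and polynomial time means polynomial in $T$ and the size of the arms.

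\subsection{The Relaxation}

Let $\JLP$ be the value of the following linear program in variables $\pi\ge0$:
\[
\begin{array}{lll}
\max & \sum_{i,t,x,a}\pi_i(x,a,t)\,r_i(x,a)\\[2pt]
\text{s.t.} & \sum_a\pi_i(x,a,1)=\mathbf 1_{x=x_i^0} & \forall i,x,\\[2pt]
& \sum_a\pi_i(x,a,t)=\sum_{x',a'}P_i(x',a',x)\,\pi_i(x',a',t-1) & \forall i,x,\ t>1,\\[2pt]
& \sum_{i,x}\sum_{a\ne\phi}\pi_i(x,a,t)\le k & \forall t.
\end{array}
\]
The state-action frequencies of any policy are feasible, so $\JLP\ge J^*$. This program has one capacity constraint per period, whereas \citet{FM08} keep only their sum.

Fix an optimal $\pi$. Run arm $i$ by itself, choosing action $a$ in state $x$ and period $t$ with probability proportional to $\pi_i(x,a,t)$. We call the resulting random trajectory the \emph{plan} of the arm. If the $\ell$th pull of a plan falls in period $d$, we say that it has \emph{depth} $\ell$, \emph{date} $d$ and \emph{slack} $w=d-\ell$. Slack is nondecreasing along a plan. The plans are independent, their expected total reward is $\JLP$, and
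\begin{equation}\label{eq:cap}
E[\text{number of planned pulls with date }t]\le k\qquad\text{for every }t.
\end{equation}

Because an idle arm is frozen, a plan can be carried out at any pace. After making $\ell$ pulls, we sample the plan's idle decisions until we find the date and action of pull $\ell+1$, or learn that there is none. That pull is now \emph{pending}, and its outcome has the same law whenever it is made. We may therefore regard the plans as drawn in advance and revealed one pull at a time.

A \emph{scheduler} makes at most $k$ pending pulls in each period, using only what has been revealed. An arm \emph{waits} in a period if it has a pending pull that is not made. In the analysis we let the scheduler run forever, although only its first $T$ periods are implemented.

A scheduler is \emph{$\gamma$-faithful} if, for every arm and conditional on its entire plan, each pull of that plan is made by its date with probability at least $\gamma$. Linearity of expectation gives the following.

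\begin{lemma}\label{le:faithful}
A $\gamma$-faithful scheduler earns at least $\gamma\JLP$. This remains true if the rewards, in both the bandit and the relaxation, are nonnegative functions $r_i(x,a,t)$ that are nonincreasing in $t$.
\end{lemma}

\section{A Priority Rule with Few Sessions}\label{sec:simple}

Consider a \emph{pool} of arms that is given $k(t)$ slots in period $t$, where $k(t)$ may be random. Suppose that every pull has a \emph{key}, which is known once the pull is pending and is nondecreasing along each plan. The \emph{priority rule} makes the $k(t)$ pending pulls with the smallest keys, or all of them if there are fewer. Ties are broken by arm index. Let $N(\kappa,t)$ be the number of planned pulls in the pool with key at most $\kappa$ and depth at most $t$.

\begin{lemma}\label{le:priority}
On every sample path:
\begin{enumerate}
\item[(a)] $N(\kappa,t)/t$ is nonincreasing in $t$.
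\item[(b)] If an arm whose pending key is at most $\kappa$ waits in period $t$, then
\[
N(\kappa,t)\ \ge\ S(t):=\sum_{s=1}^t\min\{k(s),k(t)\}.
\]
\item[(c)] If $k(t)$ is constant, an arm has no more sessions than it has distinct keys.
\end{enumerate}
\end{lemma}

\begin{proof}
If arm $i$ has $L_i$ pulls with key at most $\kappa$, then $N(\kappa,t)/t=\sum_i\min(L_i/t,1)$. This gives (a).

In (b), at least $k(t)$ arms have pending keys at most $\kappa$ in period $t$, and hence also in every period $s\le t$. So at least $\min\{k(s),k(t)\}$ pulls with such keys are made in period $s$. All of them have depth at most $t$.

For (c), suppose that an arm is pulled and its next pull has the same key. The set of arms ranked ahead of it can only shrink, so it is pulled again in the next period.
\end{proof}

For an integer $D\ge1$, the \emph{slack key} of a pull is $\min(d,Dw)$. Most pulls are thus ranked by date, but the key of a nearly always busy arm grows only when its plan idles. Let $Y(s,v)$ be the number of planned pulls in the pool with date at most $s$ and slack at most $v$. A pull with slack key at most $\kappa$ has $d\le\kappa$ or $w\le\kappa/D$. Under slack keys we therefore have
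\begin{equation}\label{eq:NY}
N(\kappa,t)\le Y\big(t+\lfloor\kappa/D\rfloor,\ \kappa\big)\qquad\text{for }t\ge\kappa.
\end{equation}

We say that an integer level $\kappa\ge1$ is \emph{clear} if no arm whose pending slack key is at most $\kappa$ waits in any period $t\ge\kappa$.

\begin{lemma}\label{le:clear}
Let $1\le A\le W$ be integers, and suppose that all levels in $[A,W]$ are clear.
\begin{enumerate}
\item[(a)] An arm whose pending pull has date $d$ and slack key at most $W$ can wait only in periods $t<\max(A,d)$.
\item[(b)] If $W\ge DA$, every pull with depth $\ell$ and slack less than $A$ is made by period $\ell+A-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), use the level equal to the larger of $A$ and the slack key. This level is at most $\max(A,d)$.

In (b), part (a) applies to the pull and to its predecessors. If the arm never waits before making the pull, it makes it in period $\ell$. Otherwise let $t$ be the last such wait, and let the pull then pending have depth $\ell'$ and date $d'$. The pull is made in period
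\[
t+1+\ell-\ell'\le\max(A,d')+\ell-\ell'\le\ell+A-1.\qedhere
\]
\end{proof}

In particular, a pull with slack $w$ is on time if the levels in $[w+1,D(w+1)]$ are clear. This range spans a factor of $D$, whatever the horizon.

Following \citet{FM08}, we say that the plans have \emph{decreasing returns} if the expected reward from the first $m$ pulls of each plan is concave in $m$. This holds for their `coins', which have a single pull action whose rewards form a nonnegative supermartingale. Indeed, pull $m+1$ occurs only if pull $m$ does, and on that event the expected reward of the next state is at most the reward of pull $m$.

\begin{theorem}\label{th:simple}
There is an absolute constant $C$ such that the following holds for $T\ge2$, $0<\epsilon\le1/8$ and $k\ge C\epsilon^{-2}\log(1/\epsilon)$. A polynomial-time scheduler with $O(\epsilon^{-1}\log T)$ sessions per arm is $(1-7\epsilon)$-faithful. If the plans have decreasing returns, a polynomial-time scheduler with $O(\epsilon^{-1}\log(1/\epsilon))$ sessions per arm earns at least $(1-8\epsilon)\JLP$.
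\end{theorem}

\begin{proof}
Retain each arm independently with probability $1-6\epsilon$. Put $D=\lceil1/\epsilon\rceil$ and fix an integer $A_0\ge1$. Run the priority rule on the retained arms with $k$ slots. The key of a pull is the larger of $A_0$ and its slack key, rounded up to a power of $1+\epsilon$.

Condition on the plan of one retained arm, and fix $A\ge A_0$. Suppose that a level $\kappa\in[A,DA]$ is not clear. By Lemma~\ref{le:priority}(a,b), at least $k\kappa$ retained pulls have depth at most $\kappa$ and slack key at most $(1+\epsilon)\kappa$. Their dates are at most $(1+2\epsilon)\kappa$. Choose $y=A(1+\epsilon)^j$, with $j$ an integer, so that $y\le\kappa<(1+\epsilon)y$. Then at least $ky$ retained pulls have dates at most $(1+4\epsilon)y$.

The conditioned arm contributes at most $2y\le\epsilon ky$ of these pulls. The other contributions are independent, lie in $[0,2y]$, and by \eqref{eq:cap} have total mean at most $(1-2\epsilon)ky$. By Bernstein's inequality, the event has probability at most $e^{-\epsilon^2k/5}$. There are $O(\epsilon^{-1}\log(1/\epsilon))$ choices of $y$. So for large $C$, all levels in $[A,DA]$ are clear with probability at least $1-\epsilon$.

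The first claim follows from Lemmas~\ref{le:clear}(b) and~\ref{le:priority}(c), with $A_0=1$ and $A=w+1$.

For the second, take $A_0=\lfloor\epsilon T\rfloor+1$ and $A=\max(A_0,w+1)$. There are now $O(\epsilon^{-1}\log(1/\epsilon))$ distinct keys. Each pull of depth at most $T-\lfloor\epsilon T\rfloor$ is made by period $T$ with conditional probability at least $1-7\epsilon$. By concavity, these pulls carry expected reward at least $(1-\epsilon)\JLP$.
\end{proof}

\section{A Sharp Uniform Bound}\label{sec:main}

The rule above loses $O(\sqrt{\log k/k})$ because it discards enough arms to make an overload unlikely. If only a fraction $O(1/\sqrt k)$ is discarded, overloads occur with constant probability, and we must choose who bears them.

We place almost all arms in a main pool and the rest in side pools of geometrically increasing size. When the main pool sees an overload coming, it borrows slots from a side pool, and it calls on large side pools very rarely. Two points need care. First, a loan must begin before the overload arrives. Second, an arm with no slack may be exposed at arbitrarily many time scales, so the test that triggers a loan must not get a fresh chance to fail at each of them.

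\subsection{The Lending Policy}

We assume that $k$ exceeds a sufficiently large absolute constant. Put
\[
b=\lceil\sqrt k\rceil,\qquad h=\lceil2\log\ln k\rceil,\qquad\eta_c=16^{-c}.
\]
Then $2^h\ge\ln^2k$, and any quantity $2^{O(h)}$ is bounded by a power of $\ln k$.

\paragraph{Pools.}
For $c=1,\dots,h$, side pool $c$ has load $m_c$, reserve $e_c$, loan size $g_c$ and key parameter $D_c$, where
\[
m_c=8\cdot512^c\,b,\qquad e_c=\lceil2^{-c}b\rceil,\qquad g_c=2\cdot32^c\,b,\qquad D_c=64\cdot1024^c.
\]
It owns $k_c=m_c+e_c$ slots. These values are chosen so that
\begin{equation}\label{eq:par}
\eta_cg_c=2^{c+1}b,\qquad\eta_cm_c=4g_c,\qquad m_c/D_c\le e_c/8.
\end{equation}
The main pool, numbered $0$, owns $k_0=k-\sum_{c\ge1}k_c$ slots and has $m_0=k_0-5b$ and $D_0=b$.

Each arm independently joins pool $c\in\{0,\dots,h\}$ with probability $m_c/k$. With the remaining probability, which is at most $7b/k$, it is discarded. By \eqref{eq:cap}, pool $c$ has on average at most $m_c$ planned pulls per date. Each pool runs the priority rule with slack keys and parameter $D_c$.

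\paragraph{Cutoffs.}
Let $\Lambda(t,v)$ be the expected number of planned pulls, over all $n$ arms, with date at most $t$ and slack greater than $v$. For $c=1,\dots,h$, put $\sigma_c(1)=2$ and, for $t\ge2$,
\[
\sigma_c(t)=
\begin{cases}
\sigma_c(t-1)&\text{if }\Lambda(t,\sigma_c(t-1))\le\eta_ckt,\\
2t&\text{otherwise.}
\end{cases}
\]
In the second case, and at $t=1$, we say that $\sigma_c$ is \emph{reset}. Since slack is less than date, the times of successive resets of $\sigma_c$ differ by a factor of more than $2$. Put $\tau_c(t)=\max_{j\le c}\sigma_j(t)$ and $\tau_0(t)=2$. These cutoffs are deterministic and satisfy
\begin{equation}\label{eq:cut}
\tau_c(t)\le2t,\qquad\Lambda(t,\tau_c(t))\le\eta_ckt.
\end{equation}

\paragraph{Shells.}
For each period $t$ and $j=0,\dots,h$, put $t_j=t-\lfloor\eta_jt\rfloor$. Let $R_j(t)$ be the set of planned pulls of the main pool with date at most $t_j$ and slack at most $\tau_j(t)$. These sets increase with $j$, and $R_0(t)$ is empty. Let $X_j(t)$ be the size of the \emph{shell} $R_j(t)\setminus R_{j-1}(t)$. By \eqref{eq:cap} and \eqref{eq:cut},
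\begin{equation}\label{eq:shell}
EX_j(t)\le\min(1,2\eta_{j-1})\,kt.
\end{equation}

At the start of period $t_j$, the scheduler forms an estimate $\hat X_j(t)$. It counts the pulls of the shell that have been made or are pending. It then adds $(t_j-d)^+$ for each arm of the main pool whose pending pull has date $d$ and slack at most $\tau_j(t)$. Any unrevealed pull of the shell belongs to such an arm and has its date in $(d,t_j]$. Hence $\hat X_j(t)\ge X_j(t)$.

\paragraph{Loans.}
For $c=1,\dots,h$, we say that \emph{alarm $(c,t)$ sounds} if, for some $1\le j\le c$,
\begin{equation}\label{eq:alarm}
\hat X_j(t)-EX_j(t)>2^c\,4^{-j}\,bt.
\end{equation}
Whether it sounds is known at the start of period $t_c$. Pool $c$ lends $g_c$ slots to the main pool in period $s$ exactly when alarm $(c,t)$ sounds for some $t$ with $t_c\le s\le t$.

This completes the policy. The pools hold $k$ slots in total at all times. Only alarms with $t\le2T$ affect the first $T$ periods. The required expectations can be computed arm by arm, by a forward recursion over state, period and depth. So the policy runs in polynomial time.

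\subsection{Analysis}

Fix one arm, and write $\Pr'$ for probability conditional on its plan and its pool. Expectations remain unconditional. We need a concentration bound that holds at all times at once, provided the slack cutoffs stay fixed. Its proof is in the appendix.

\begin{lemma}\label{le:uniform}
There is an absolute constant $K$ with the following property. Fix a pool, integers $1\le u\le v$, and reals $\eta\in[1/k,1]$ and $z>0$. With $\Pr'$-probability at least $1-K\eta^{-3}e^{-z/K}$, for all integers $0\le s'\le s$, the count $Z=Y(s,v)-Y(s',u)$ satisfies
\[
EZ\le\eta k\max(s,v)\quad\Longrightarrow\quad Z-EZ\le z\sqrt{\eta k}\,\max(s,v).
\]
\end{lemma}

Taking $s'=0$ gives a bound on $Y(s,v)$ itself. When $z=2^h$, the failure probability is at most $k^{-3}$ for every $\eta$.

We first show that the loans protect the main pool.

\begin{lemma}\label{le:mainpool}
For each even integer $v\ge2$, with $\Pr'$-probability at least $1-k^{-2}$, all levels in $[v/2,v]$ are clear in the main pool.
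\end{lemma}

\begin{proof}
For $t\ge v/2$, put $u(t)=\min(v,\tau_h(t))$. A reset at any time from $v/2$ onward makes $\tau_h$ at least $v$ from then on. So $u(t)$ takes at most two values. Apply Lemma~\ref{le:uniform} with $z=2^h$ and $\eta=3\eta_h$ to each of them, and once more with $\eta=1$ and $u=v$. All of these conclusions hold with probability at least $1-k^{-2}$. Assume that they do.

Fix $\kappa\in[v/2,v]$ and $t\ge\kappa$, and put $s=t+\lfloor\kappa/b\rfloor$. Then $\max(s,v)\le2t$ and $m_0s\le(m_0+b)t$. Let $c$ be the largest index for which alarm $(c,t)$ sounds, with $c=0$ if there is none. We claim that
\begin{equation}\label{eq:demand}
Y(s,v)\le(m_0+2b+2^{c+1}b)\,t.
\end{equation}

If $c=h$, the conclusion for $\eta=1$ gives $Y(s,v)\le m_0s+2^{h+1}bt$, which suffices.

Suppose that $c<h$. Use the silence of alarm $(c+1,t)$ for the shells $j\le c+1$, and the silence of alarm $(j,t)$ for each shell $j>c+1$. Since $X_j\le\hat X_j$,
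\[
|R_h(t)|-E|R_h(t)|\le\Big(\sum_{j=1}^{c+1}2^{c+1}4^{-j}+\sum_{j>c+1}2^{-j}\Big)bt\le2^{c+1}bt.
\]
The pulls counted by $Y(s,v)$ that lie outside $R_h(t)$ number $Z=Y(s,v)-Y(t_h,u(t))$. We have
\[
EZ\le k(s-t_h)+\Lambda(t,\tau_h(t))\le(1/b+2\eta_h)kt\le3\eta_hkt,
\]
so $Z-EZ\le2^h\sqrt{3\eta_hk}\cdot2t\le bt$. The pulls counted by $Z$ and those in $R_h(t)$ are distinct and have dates at most $s$. Hence $E|R_h(t)|+EZ\le m_0s$. As $Y(s,v)\le|R_h(t)|+Z$, this proves \eqref{eq:demand}.

We now count slots. If $c=0$, then $S(t)\ge k_0t=(m_0+5b)t$. If $c\ge1$, the main pool has at least $k_0+g_c$ slots in each of the periods $t_c,\dots,t$. There are at least $\eta_ct$ such periods, so \eqref{eq:par} gives $S(t)\ge(m_0+5b+2^{c+1}b)t$. In both cases, \eqref{eq:NY} and \eqref{eq:demand} give $N(\kappa,t)<S(t)$. By Lemma~\ref{le:priority}(b), level $\kappa$ is clear.
\end{proof}

That proof used only the inequality $\hat X_j\ge X_j$. We can now use its conclusion to show that the estimates are accurate, and therefore that alarms are rare.

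\begin{lemma}\label{le:alarm}
Fix $1\le j\le c\le h$ and integers $2\le u\le v$. The $\Pr'$-probability that \eqref{eq:alarm} holds for some $t$ with $(\tau_{j-1}(t),\tau_j(t))=(u,v)$ is at most
\[
p_c:=K\,16^{3c}\exp\big(-2^c/(24K)\big)+1/k.
\]
\end{lemma}

\begin{proof}
For every such $t$, we have $X_j(t)=Y(t_j,v)-Y(t_{j-1},u)$ and $v\le2t$. By \eqref{eq:shell} and $t_j\ge15t/16$,
\[
EX_j(t)\le\eta kt_j,\qquad\text{where }\eta=\min(1,\,36\cdot16^{-j}).
\]
(For $j=1$ this is just \eqref{eq:cap}.) Apply Lemma~\ref{le:uniform} with this $\eta$ and $z=2^c/24$. Except with probability $p_c-1/k$, for all such $t$,
\[
X_j(t)-EX_j(t)\le\frac{2^c}{24}\cdot6\cdot4^{-j}b\cdot2t=\tfrac12\,2^c4^{-j}bt.
\]

It remains to bound $\hat X_j(t)-X_j(t)$. Put $A=\lceil v/k\rceil$. The interval $[A,bv]$ is covered by $O(\log k)$ dyadic ranges. By Lemma~\ref{le:mainpool}, all of its levels are clear in the main pool, except with probability at most $1/k$. Assume that they are.

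If an arm's pending pull has date $d$ at the start of period $s$, call $s-d$ its \emph{lateness}. Consider an arm of the main pool whose pending slack is at most $v$. Its pending key has been at most $bv$ throughout. Its lateness starts at no more than $0$ and does not increase when it is pulled. After a wait, its lateness is at most $\max(A,d)-d\le A-1$, by Lemma~\ref{le:clear}(a). So its lateness never exceeds $A-1$.

The difference $\hat X_j(t)-X_j(t)$ is at most the total positive lateness of these arms at the start of period $t_j$. If $A=1$, this total is zero. If $A\ge2$, then $A\le2v/k\le4t/k\le t_j$. By Lemma~\ref{le:clear}(a), none of these arms with positive lateness waits in period $t_j$, so there are at most $k$ of them. In either case,
\[
\hat X_j(t)-X_j(t)\le k(A-1)\le v\le2t\le\tfrac12\,2^c4^{-j}bt,
\]
because $2^c4^{-j}b\ge2^{-h}b\ge4$. Adding the two bounds shows that \eqref{eq:alarm} fails.
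\end{proof}

Next we turn to the side pools. The idea is that a cutoff stays frozen until a noticeable share of the load has slack above it. By that time, the arms with smaller slack fit into their pool even while it is lending. So a given pull is exposed to only a few values of the cutoffs, however long the horizon.

\begin{lemma}\label{le:side}
Fix $1\le c\le h$ and an integer $A\ge1$. With $\Pr'$-probability $1-O(c^3p_c)$, all levels in $[A,D_cA]$ are clear in pool $c$.
\end{lemma}

\begin{proof}
In this proof $N$, $Y$ and $S$ refer to pool $c$. Put $W=D_cA$. Let $t^*$ be the first $t\ge2W$ with $\Lambda(t,W)>\eta_ckt$, and let $t^*=\infty$ if there is none. Consider three events:
\begin{enumerate}
\item[(i)] Pool $c$ lends in no period of $[A/D_c,\,t^*]$.
\item[(ii)] $N(\kappa,\kappa)\le(m_c+e_c/2)\kappa$ for all integers $\kappa\in[A,W]$.
\item[(iii)] Either $t^*=\infty$ or $Y(t^*,W)\le(m_c-3g_c)t^*$.
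\end{enumerate}

If (i) fails, then alarm $(c,t)$ sounds for some $t\in[A/D_c,\,2t^*]$. For $j\le c$, we count the resets of $\sigma_j$ in this interval. Since resets are more than a factor of $2$ apart, there are $O(\log D_c)=O(c)$ of them before $2W$ and at most one in $[t^*,2t^*]$. There is also at most one in $[2W,t^*)$. Indeed, after such a reset $\sigma_j\ge W$, so for every later $t<t^*$,
\[
\Lambda(t,\sigma_j(t-1))\le\Lambda(t,W)\le\eta_ckt\le\eta_jkt.
\]
Thus $(\tau_1(t),\dots,\tau_c(t))$ takes $O(c^2)$ values on the interval. Applying Lemma~\ref{le:alarm} to each value and each $j\le c$ shows that (i) fails with probability $O(c^3p_c)$.

For (ii) and (iii), use Lemma~\ref{le:uniform} with $\eta=m_c/k$, $z=2^h$ and $s'=0$. Note that $2^h\sqrt{m_c}\le e_c/8$ for large $k$. Given $\kappa$, let $v$ be the power of $2$ in $[\kappa,2\kappa)$. By \eqref{eq:NY} and \eqref{eq:par}, the lemma gives
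\[
N(\kappa,\kappa)\le Y\big(\kappa+\lfloor\kappa/D_c\rfloor,v\big)\le(m_c+e_c/8)\kappa+(e_c/8)\,2\kappa.
\]
Only $O(c)$ values of $v$ are needed. If $t^*<\infty$, its definition gives
\[
EY(t^*,W)\le(1-\eta_c)m_ct^*=(m_c-4g_c)t^*,
\]
and the lemma bounds the deviation by $e_ct^*/8\le g_ct^*$. So (ii) and (iii) fail with probability $O(ck^{-3})$.

Assume that all three events hold, and fix $\kappa\in[A,W]$ and $t\ge\kappa$. By Lemma~\ref{le:priority}(b), it suffices to show that $N(\kappa,t)<S(t)$.

If $t\le t^*$, the pool lends in at most $A/D_c\le t/D_c$ of the first $t$ periods, and it does not lend in period $t$. Hence $S(t)\ge(k_c-g_c/D_c)t\ge(m_c+7e_c/8)t$. By (ii) and Lemma~\ref{le:priority}(a), this exceeds $N(\kappa,t)$.

If $t>t^*$, put $t'=t^*-A$, so that $t'\ge W$. By Lemma~\ref{le:priority}(a), \eqref{eq:NY} and (iii),
\[
\frac{N(\kappa,t)}t\le\frac{N(W,t')}{t'}\le\frac{Y(t^*,W)}{t'}\le(m_c-3g_c)\Big(1+\frac1{D_c}\Big)<m_c-g_c\le\frac{S(t)}t.\qedhere
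\]
\end{proof}

We can now prove the main result.

\begin{theorem}\label{th:main}
There are absolute constants $C,C'>0$ such that the following hold for every $k$.
\begin{enumerate}
\item[(a)] For every bandit with $k$ simultaneous pulls, a polynomial-time scheduler is $(1-C/\sqrt k)$-faithful. In particular, it earns at least $(1-C/\sqrt k)\JLP$.
\item[(b)] There is a bandit with $k$ simultaneous pulls for which $J^*\le(1-C'/\sqrt k)\JLP$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) By increasing $C$, we may assume that $k$ is large. Run the lending policy. Condition on the plan of one arm, fix a pull with slack $w$, and put $A=w+1$. If the arm joins pool $c$, then by Lemma~\ref{le:clear}(b) the pull is on time whenever the levels in $[A,D_cA]$ are clear there. By Lemmas~\ref{le:mainpool} and~\ref{le:side}, the probability that the pull is not made on time is at most
\[
\frac{7b}k+O\Big(\frac{\log k}{k^2}\Big)+\sum_{c=1}^h\frac{m_c}k\,O(c^3p_c)
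=O\Big(\frac1{\sqrt k}\Big)\Big(1+\sum_{c=1}^h512^cc^3p_c\Big).
\]
The last sum is bounded. The first term of $p_c$ decays doubly exponentially in $c$, and the second contributes $2^{O(h)}/k$ in total.

(b) Take $T=3$ and $n=2k$. The first pull of an arm pays nothing and reveals whether the arm is good, which it is with probability $1/2$. The second pull of a good arm pays $1$, and no other pull pays. The relaxation can test $k$ arms in each of the first two periods and pull all good arms in the third. So $\JLP\ge k$.

Let $G$ be the number of good arms. For any policy, let $U$ be the number of arms never pulled, and let $G'$ be the number of good arms among the rest. Then $EG'=k-EU/2$ and $G'\ge G-U$. There are at most $3k$ pulls, so the reward is at most
\[
\min(G',k+U)\le G'-(G-k-2U)^+.
\]
The expected reward therefore falls short of $k$ by at least
\[
E\big[U/2+(G-k-2U)^+\big]\ge\tfrac14E(G-k)^+=\Omega(\sqrt k).\qedhere
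\]
\end{proof}

\section{The Price of Irrevocability for General Bandits}\label{sec:price}

Let $J^{(q)}$ be the best value among policies with at most $q$ sessions per arm. For $T\ge4$, put
\[
\psi(q,T)=\min\left\{1,\ \frac q{\log T}\,\log\Big(2+\frac{\log T}q\Big)\right\}.
\]
We first give a policy and then a matching instance.

\begin{lemma}\label{le:bands}
For every $k$ and $q$, a polynomial-time scheduler with at most $q$ sessions per arm is $\Omega(\psi(q,T))$-faithful.
\end{lemma}

\begin{proof}
Fix an integer $Q\ge2$. A pull with slack $w$ lies in \emph{band} $\lfloor\log_Q(w+1)\rfloor$, so there are $B=\lfloor\log_QT\rfloor+1$ bands. Put $p=\min(1,q/B)$, and suppose that $p(Q+1)\le3$.

Retain each arm independently with probability $1/10$, and let it choose $\min(q,B)$ bands uniformly at random. The key of a pull is the smallest chosen band that is at least its own band. If there is no such band, the arm stops. Run the priority rule with $k$ slots. By Lemma~\ref{le:priority}(c), each arm has at most $q$ sessions.

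Condition on the plan of one arm. Fix a pull in band $\beta$, and put $t=Q^\beta\le w+1$. With probability $p/10$, the arm is retained and chooses $\beta$. If it then waits $t$ times before making the pull, the other arms make $kt$ pulls with key at most $\beta$ in those periods, and at most $t$ each. So they contribute at least $kt$ to $N(\beta,t)$.

A pull of depth at most $t$ has date at most $2t$ if its band is below $\beta$, and at most $(Q+1)t$ if its band is $\beta$. In the second case it counts only if its arm chose $\beta$. By \eqref{eq:cap}, the expected contribution of the other arms is at most $(2+p(Q+1))kt/10\le kt/2$. By Markov's inequality, with probability at least $1/2$ the arm waits at most $t-1\le w$ times, and the pull is then on time. So the scheduler is $p/20$-faithful.

It remains to choose $Q$. Put $y=(\log T)/q$. If $y\le4$, take $Q=2$, which gives $p\ge1/5$. If $y>4$, take $Q=\lfloor\sqrt y\rfloor$. Then $(\log Q)/(2y)\le p\le(\log Q)/y$. Hence $p(Q+1)\le3$ and $p=\Omega(\log(2+y)/y)$.
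\end{proof}

The instance uses rare branches that consume the rest of the horizon. This device appears in the example of \citet{GKMR11}.

\begin{lemma}\label{le:hard}
For every $k$, $q$ and $T\ge4$, there is a bandit with $J^{(q)}=O(\psi(q,T))\,J^*$ and $J^*>0$. Its arms are identical and have a single pull action.
\end{lemma}

\begin{proof}
Put $M=\lfloor\frac12\log T\rfloor$ and $n=k2^M$. Each arm moves along a line. For $j=0,\dots,M-1$, its $2^j$th pull on the line is \emph{checkpoint} $j$. With probability $1/(nM)$, this pull diverts the arm permanently to a branch of $T-2^{M+j}$ further pulls, the last of which pays $1$. No other pull pays. Call checkpoint $j$ \emph{timely} if it is passed by period $2^{M+j}$. Only a timely checkpoint can lead to a reward.

Pulling the arms in rotation, $k$ at a time, makes every checkpoint timely. Do so until some arm is diverted, and then finish its branch. This shows that $J^*\ge1-(1-1/(nM))^{nM}\ge1/2$.

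Now take a policy with at most $q$ sessions per arm. Its value is at most the expected number of timely checkpoints, divided by $nM$. Put $z=\lceil\log(2+M/q)\rceil$. Call a timely checkpoint $j$ \emph{long} if the arm passes checkpoint $j+z$ in the same session. Each session contains at most $z$ timely checkpoints that are not long.

An arm whose checkpoint $j$ is long has received $2^{j+z}$ pulls by period $2^{M+j}+2^{j+z}$. For each $j$, there are thus at most $k(2^{M-z}+1)=n(2^{-z}+2^{-M})$ such arms. Therefore
\[
J^{(q)}\le\frac{qz}M+2^{-z}+2^{-M}\le\frac{q(z+2)}M.
\]
Together with $J^{(q)}\le J^*$, this proves the lemma.
\end{proof}

Lemmas~\ref{le:faithful}, \ref{le:bands} and~\ref{le:hard} give the following.

\begin{theorem}\label{th:price}
For all $k,q\ge1$ and $T\ge4$, the infimum of $J^{(q)}/J^*$ over bandits with $k$ simultaneous pulls, horizon $T$ and $J^*>0$ is $\Theta(\psi(q,T))$. In particular, irrevocable policies can guarantee a fraction $\Theta(\log\log T/\log T)$ of the optimum, and no more.
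\end{theorem}

\section{Concluding Remarks}\label{sec:end}

When idle arms are frozen, the worst-case relative gap of Whittle's relaxation is $\Theta(1/\sqrt k)$, and this accuracy can be attained in polynomial time. The horizon affects only how often arms must be brought back. We close with some limits of these results and the questions they leave.

\begin{itemize}
\item The frozen-arm assumption cannot simply be dropped. Give each $(k+1)$-subset of the $n$ arms its own period. Let an arm pay $1$ if it is pulled in the period of every subset that contains it, and nothing otherwise. This restless bandit has $J^*=k$, while its relaxation earns at least $nk/(k+1)$. Which restless bandits admit a bound that is free of $T$?

\item The constant in Theorem~\ref{th:main}(a) is very large, and we have not tried to reduce it. The rule of Theorem~\ref{th:simple} is the one we would expect to be useful in practice, although we report no experiments. For small $k$, our bounds do not improve on the factor $4/27$ of \citet{Ma18}.

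\item Theorem~\ref{th:main}(b) shows that the bound is sharp against the relaxation. It is not a computational lower bound. Can a polynomial-time policy always earn a fraction $1-o(1/\sqrt k)$ of $J^*$ itself?
\end{itemize}

\appendix
\section{Proof of Lemma~\ref{le:uniform}}

Put $m=\eta k\ge1$. The conditioned arm contributes between $0$ and $s$ to $Z$, and deleting it cannot increase $EZ$. It therefore suffices to prove the bound for the remaining arms, without conditioning, and with $z-1$ in place of $z$.

Write $F^\circ=F-EF$. Suppose that $F$ is a sum of independent $[0,2]$-valued random variables, that $EF\le\mu$, and that $\mu,y\ge1$. Bernstein's inequality gives
\begin{equation}\label{eq:bern}
\Pr\big(|F^\circ|>y\sqrt\mu\big)\le2e^{-y/6}.
\end{equation}
Fix $y\ge1$ for the rest of the proof.

\paragraph{Step 1: a monotone normalization.}
Let $Y_i(s,v)$ be the contribution of arm $i$ to $Y(s,v)$, extended to real $s\ge0$ by linear interpolation. Put
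\[
f_v(s)=\max(v,s-v),\qquad G_v(s)=\sum_i\frac{Y_i(s,v)}{f_v(s)}.
\]
We have $f_v(s)\le\max(s,v)\le2f_v(s)$. So every summand lies in $[0,2]$, and $EG_v(s)\le2k$.

Every summand is nondecreasing on $[0,2v]$. We claim that it is nonincreasing on $[2v,\infty)$. This is clear on a unit interval where $Y_i$ is constant. Suppose instead that $Y_i$ increases on $[s,s+1]$, for an integer $s\ge2v$. Then arm $i$ has a pull with date $s+1$ and slack at most $v$. This pull has at least $s-v$ predecessors, all with slack at most $v$, so $Y_i(s,v)\ge s-v$. Hence $(Y_i(s,v)+x)/(s-v+x)$ is nonincreasing in $x\in[0,1]$, which proves the claim.

Put $G_v(\infty)=0$. By continuity, we can split $[0,\infty]$ into at most $6/\eta$ deterministic intervals such that, on each, all summands are monotone in the same direction and $EG_v$ changes by at most $m$. Call these the $v$-intervals. Define $G_u$ and the $u$-intervals in the same way.

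\paragraph{Step 2: oscillation on one interval.}
Bisect a $v$-interval repeatedly, each time halving the change in $EG_v$. Stop at generation $J=\lfloor\log m\rfloor$. The absolute change of $G_v$ across an interval of generation $j$ is a sum of independent $[0,2]$-valued variables with mean at most $m2^{-j}$. By \eqref{eq:bern}, $G_v^\circ$ changes by at most $y2^{-j/4}\sqrt m$ across every interval of every generation $j\le J$, except with probability
\[
\sum_{j\ge0}2^{j+1}\exp(-y2^{j/4}/6)=O(e^{-y/12}).
\]
Any initial segment of the $v$-interval consists of at most one interval from each generation, followed by part of an interval of generation $J$. On that last part, monotonicity shows that $EG_v$ changes by at most $2$ and $G_v$ by at most $2+y\sqrt m$. Summing over generations, $G_v^\circ$ oscillates by $O(y\sqrt m)$ on the $v$-interval.

Except with probability $O(\eta^{-1}e^{-y/12})$, this holds on all $v$-intervals, and likewise for $G_u^\circ$ on all $u$-intervals.

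\paragraph{Step 3: finitely many reference pairs.}
For a pair $s'\le s$,
\[
\frac Z{f_v(s)}=G_v(s)-\rho\,G_u(s'),\qquad\text{where }\rho=\frac{f_u(s')}{f_v(s)}\in[0,2].
\]
Consider the pairs that satisfy $EZ\le m\max(s,v)$. Classify them by the $v$-interval of $s$, the $u$-interval of $s'$ and the value of $\lfloor\rho/\eta\rfloor$. There are $O(\eta^{-3})$ classes. In each nonempty class, fix a reference pair $(s_0',s_0)$, with corresponding values $Z_0$ and $\rho_0$.

The variable $Z_0/f_v(s_0)$ is a sum of independent $[0,2]$-valued terms with mean at most $2m$. By \eqref{eq:bern}, except with probability $O(\eta^{-3}e^{-y/6})$, every reference pair satisfies
\[
|Z_0^\circ|/f_v(s_0)\le y\sqrt{2m}\qquad\text{and}\qquad|G_u^\circ(s_0')|\le y\sqrt{2k}.
\]
For any pair in the same class,
\[
\frac{Z^\circ}{f_v(s)}=\frac{Z_0^\circ}{f_v(s_0)}+\big(G_v^\circ(s)-G_v^\circ(s_0)\big)-\rho\big(G_u^\circ(s')-G_u^\circ(s_0')\big)-(\rho-\rho_0)\,G_u^\circ(s_0').
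\]
Each term is $O(y\sqrt m)$. For the last one, use $|\rho-\rho_0|\le\eta$ and $\eta\sqrt k\le\sqrt m$.

Thus, for an absolute constant $K_1$ and except with probability $O(\eta^{-3}e^{-y/12})$, all of these pairs satisfy $Z^\circ\le K_1y\sqrt m\,\max(s,v)$. Taking $y=(z-1)/K_1$ proves the lemma for $z\ge K_1+1$. For smaller $z$, the statement is vacuous once $K$ is large enough. \qed

\end{document}
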